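\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\FF{\mathcal{F}}
\def\TT{\mathcal{T}}
\def\epsilon{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Quasiperiodic interval exchanges and translation flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every minimal translation of a torus, of any dimension $d$, is measurably isomorphic to an interval exchange whose number of intervals depends only on $d$. Hence every minimal linear flow on a torus is isomorphic to the vertical flow of a translation surface. Every odometer is also isomorphic to an interval exchange. On the other hand, the number of intervals has to grow with $d$, and almost every translation of the infinite dimensional torus is not even a factor of an interval exchange.
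\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Quasiperiodicity in interval exchanges}
An \emph{interval exchange} is a bijection of $[0,1)$ that rearranges finitely many subintervals by translations. We always endow it with Lebesgue measure. An exchange of two intervals is a rotation of the circle, but in higher genus quasiperiodicity typically disappears. Avila and Forni \cite{AF} proved that typical interval exchanges and translation flows of higher genus are weak mixing. Avila and Delecroix \cite{AD} obtained weak mixing in almost every direction on each non-arithmetic Veech surface. Arana-Herrera, Chaika and Forni \cite{ACF} extended this to every translation surface without an affine map to the circle.

These theorems say that quasiperiodic motion is rare. We ask which quasiperiodic motions can occur.

The known examples are special. The Arnoux--Yoccoz interval exchange is isomorphic to a translation of $\T^2$ with cubic coordinates \cite{Ar}. The Arnoux--Rauzy family \cite{AR} contains further examples, with frequency vectors in a set of measure zero. Ferenczi, Holton and Zamboni \cite{FHZ} found non-trivial exchanges of three intervals isomorphic to circle rotations. Other constructions of eigenvalues appear in \cite{FZ,GP,AD,ABHH}. It turns out that there is no restriction at all, either on the dimension or on the frequencies.

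\begin{theorem}\label{thm:main}
For every $d\geq1$ there is $N(d)$ such that every minimal translation of $\T^d$, endowed with Haar measure, is measurably isomorphic to an exchange of at most $N(d)$ intervals.
\end{theorem}

The same method reaches groups of eigenvalues that are not finitely generated.

\begin{theorem}\label{thm:odometer}
Every infinite odometer is measurably isomorphic to an exchange of at most $102$ intervals.
\end{theorem}

The dependence on $d$ in Theorem~\ref{thm:main} cannot be removed, and the theorem fails in infinite dimension.

\begin{theorem}\label{thm:dimension}
The set of $\alpha\in\T^d$ such that the translation by $\alpha$ is a factor of some exchange of $N$ intervals has Hausdorff dimension at most $N^2$. In particular $N(d)\geq\sqrt d$, and almost every translation of $\T^\N$ is a factor of no interval exchange.
\end{theorem}

An exchange of $N$ intervals has at most $(N-1)t+1$ itineraries of length $t$. Theorem~\ref{thm:main} therefore has the following consequence.

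\begin{corollary}
Every minimal translation of a torus has a finite measurable generating partition of linear complexity.
\end{corollary}

Codings of linear complexity were obtained by means of continued fractions for almost every translation of $\T^2$ \cite{BST,PN} and of $\T^3$ \cite{BST}. The partitions in those works have regularity properties that we do not claim for ours.

\subsection{Translation flows}
A minimal linear flow on $\T^{d+1}$ is the suspension of a minimal translation of $\T^d$ under a constant roof. The suspension of an exchange $T$ of $N$ intervals under a constant roof is a translation flow. Indeed, take a rectangle, glue its top to its bottom by $T$, and glue its vertical sides together. The resulting surface has genus at most $(N+1)/2$.

\begin{corollary}
Every minimal linear flow on $\T^{d+1}$ is measurably isomorphic to the vertical flow of a translation surface of genus at most $(N(d)+1)/2$.
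\end{corollary}

The situation on Veech surfaces is very different. By \cite{AD}, in a minimal direction of a non-arithmetic Veech surface the group of eigenvalues is finitely generated, and ratios of non-zero eigenvalues lie in the trace field. Avila and Delecroix expected a richer behavior for general translation flows, in view of the special flows with infinitely many independent eigenvalues built by Guenais and Parreau \cite{GP}. Our results show that in general the frequencies can be prescribed at will. By Theorem~\ref{thm:odometer}, finite generation fails even among flows with pure point spectrum.

\subsection{Further comments}
Our interval exchanges have a sequence of Rokhlin towers, of heights $h_k$, that fill most of the space. Each tower runs many times through the previous one and ends with a comparatively short remainder. The isomorphism type then depends only on the integers $h_k$, and the proof splits in two parts.

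The first part prescribes the heights exactly. The remainders have small measure, so their itineraries do not matter. We assemble them in auxiliary parts of the surface, using the fact that every integer beyond $E^2$ is a sum of copies of $E$ and $E+1$. The curves of an auxiliary part become long when it is used, so it must wait before it is used again. Finitely many such parts therefore suffice when $\log h_k$ grows geometrically.

The second part chooses the heights. Passing from one tower to the next spreads each level along a segment of the torus. We arrange that, infinitely often, $d$ consecutive segments span a parallelepiped whose translates tile the torus, while all later segments are much smaller. When the frequencies are Liouville, $\log h_k$ may have to grow slowly between two such events. To allow for this we nest the auxiliary parts. Each level of nesting lowers the rank of a lattice, so the depth is bounded in terms of $d$.

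The surfaces and their twists come from the constructions of Thurston \cite{Th} and Penner \cite{Pe}; see \cite{Ho,FZ} for related inductions governed by graphs. The use of successive rational approximations goes back to Anosov and Katok \cite{AK}. Del Junco \cite{dJ} proved that systems with discrete spectrum have rank one.

The isomorphisms we obtain are only measurable. We do not claim unique ergodicity, and our value of $N(d)$ is far above the lower bound. The questions of \cite{AD} about exceptional directions on Veech surfaces themselves are not settled here.

\section{Preliminaries}

\subsection{Notation}
We write $n=d+1$, and $\N$ contains $0$. The norm $|\cdot|$ is the $\ell^1$ norm. Inequalities between vectors are coordinatewise. Unless stated otherwise, the constants implied by $O$, $\ll$ and $\asymp$ depend only on $n$.

\subsection{Towers}

\begin{definition}
Let $(h_k)$ be positive integers with $\sum1/h_k<\infty$. An interval exchange $T$ \emph{has towers of heights $(h_k)$} if, for all large $k$, there is a Rokhlin tower $X_k$ of height $h_k$ whose levels are intervals, and the following holds. Let $\ell_k:X_k\to\{0,\dots,h_k-1\}$ be the level function. Then almost every $x$ satisfies, for all large $k$,
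\begin{equation}\label{eq:levels}
x\in X_k,\qquad \ell_{k+1}(x)=\ell_k(x)+j_k(x)h_k\quad\text{with } j_k(x)\in\Z.
\end{equation}
\end{definition}

Note that $0\leq j_k(x)<h_{k+1}/h_k$.

\begin{lemma}\label{lem:iso}
Let $T$ have towers of heights $(h_k)$, and let $\alpha$ generate a dense subgroup of a compact metrizable abelian group. Assume that $\ell_k(x)\alpha$ converges almost everywhere to some $\pi(x)$. Assume also that, along a subsequence, $\ell_k$ agrees with a measurable function of $\pi$ outside a set whose measure tends to $0$. Then $\pi$ is an isomorphism between $T$ and the translation by $\alpha$.
\end{lemma}

\begin{proof}
Almost every point lies in the top level of only finitely many towers, so $\pi\circ T=\pi+\alpha$. Hence $\pi$ sends Lebesgue measure to Haar measure. The measure of $X_k$ tends to $1$, and its levels are intervals of length at most $1/h_k$. So every interval is approximated in measure by unions of levels, and therefore by $\pi$-measurable sets. Thus $\pi$ generates the whole $\sigma$-algebra modulo null sets.
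\end{proof}

\subsection{Surfaces built on a tree}
Let $\TT$ be a finite tree whose vertices $c$ carry positive integers $H(c)$, called \emph{lengths}. The \emph{twist} at $c$ adds $H(c)$ to the length of every neighbor of $c$.

\begin{proposition}\label{prop:tree}
Let $\TT$ have $E$ edges, and let $b$ be a vertex with a single neighbor $a$. Consider an infinite sequence of twists, divided into rounds. Round $k$ consists of finitely many twists at vertices other than $a$ and $b$, then $K_k\geq1$ twists at $b$, and then one twist at $a$. Let $h_k$ be the length of $b$ at the start of round $k$. If
\[
\sum_k\Bigl(1-\frac{K_kh_k}{h_{k+1}}\Bigr)<\infty,
\]
then some exchange of at most $6E$ intervals has towers of heights $(h_k)$.
\end{proposition}

\begin{proof}
Note that $h_{k+1}\geq(K_k+1)h_k$. Among the vertices that are twisted infinitely often, consider the connected component of $b$. From some round on, no twist outside it affects its lengths, and these lengths tend to infinity. We replace $\TT$ by this component and discard finitely many rounds. Thus we may assume that every vertex $c$ is twisted infinitely often and that $H(c)$ is at least the degree of $c$.

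\emph{The interval exchange.} Call the vertices horizontal or vertical, so that neighbors have opposite types. Suppose that \emph{widths} $\lambda_c>0$ are given. To an edge $\{c,c'\}$ with $c$ horizontal we associate the rectangle $[0,\lambda_{c'}]\times[0,\lambda_c]$. The rectangles of a horizontal vertex are glued cyclically along their vertical sides, and those of a vertical vertex along their horizontal sides. In the resulting surface each vertex $c$ gives a cylinder, of width $\lambda_c$ and circumference $\sigma_c=\sum_{c'\sim c}\lambda_{c'}$.

The \emph{walls} of $c$ are the right sides of its rectangles if $c$ is horizontal, and their top sides if $c$ is vertical. They have length $\lambda_c$. Erect a tower of positive integer height over each wall, so that the heights over the walls of $c$ add up to $H(c)$. Let $T$ move points up the towers, and on the top levels apply the first return map to the walls of the flow in direction $(1,1)$.

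Use the coordinate $x-y$ on the walls, and lay the levels of each tower side by side. Then $T$ is an exchange of intervals of total length $\sum_c\lambda_cH(c)$. There are $2E$ walls and the return map cuts each in two, so $T$ has at most $6E$ intervals.

\emph{Twists.} Suppose that $\lambda_c>\sigma_c$. Consider the strip of width $\sigma_c$ along the top of the cylinder of $c$, or along its right boundary if $c$ is vertical. A trajectory that enters this strip in a rectangle $R$ makes exactly one turn in it. It crosses each wall of $c$ once, beginning with the one in $R$, and leaves the strip directly opposite its point of entry.

So the strip can be removed. The same map $T$ is then described by the surface in which $\lambda_c$ is replaced by $\lambda_c-\sigma_c$, with new towers whose levels are still intervals. The walls of $c$ keep the parts of their towers that lie outside the strip. If $R$ is the rectangle of $\{c,c'\}$, the new tower over the wall of $c'$ in $R$ runs through a subtower over each wall of $c$, beginning with the one in $R$, and then through the old tower. The lengths change by the twist at $c$.

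Assume that the widths stay positive through all the twists. Let $X_k$ be the tower over the unique wall of $b$ at the start of round $k$. By the description above, $X_{k+1}$ begins with $K_k$ consecutive passages through $X_k$.

\emph{Choice of the widths.} Undoing a twist adds $\sigma_c$ to $\lambda_c$ and preserves $\sum_c\lambda_cH(c)$. At the start of round $L$, put $\lambda_b=1/h_L$ and let all other widths be $0$. Now undo all earlier twists. Undoing round $k$ multiplies $\lambda_b$ by at least $K_k$. Hence at the start of round $k\leq L$,
\begin{equation}\label{eq:mass}
\lambda_bh_k\geq\prod_{l\geq k}\frac{K_lh_l}{h_{l+1}}.
\end{equation}
Let $L\to\infty$ along a subsequence. We obtain non-negative widths at all times, related by the twists, with total length $1$ and satisfying \eqref{eq:mass}. If the width of a vertex is positive at all times, so are those of its neighbors, because they are twisted infinitely often. Starting from $b$, we see that all widths are positive.

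By \eqref{eq:mass} the measure of $X_k$ tends to $1$, so almost every point lies in infinitely many $X_k$. The parts of $X_{k+1}$ where $\ell_{k+1}\geq K_kh_k$ have summable measures. Elsewhere on $X_{k+1}$, \eqref{eq:levels} holds. The Borel--Cantelli lemma concludes the proof.
\end{proof}

\section{Towers with prescribed heights}

\subsection{Adding a prescribed vector}
It is convenient to replace lengths by \emph{labels} in $\N^m$, where $m\leq n$. Twists act on labels by the same rule. Let $e_1,\dots,e_m$ be the standard basis.

An \emph{adder} attached to a vertex $x$ consists of $3n$ new vertices $y_i,y_i',y_i''$, $1\leq i\leq n$, with $y_i$ joined to $x$, $y_i'$ and $y_i''$. Only those with $i\leq m$ will be twisted. The adder is in \emph{initial position} if $y_i'$ and $y_i''$ have labels $e_i$ and $2e_i$ for $i\leq m$.

\begin{lemma}\label{lem:adder}
There is $\Theta=\Theta(n)$ with the following property. Starting from the initial position, an adder can perform the following operation any number of times, even if the labels of the $y_i$ are increased between operations. Let $v\in\N^m$ satisfy
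\begin{equation}\label{eq:adder}
|v|\geq\frac\Theta2,\qquad \min_iv_i\geq\frac{|v|}{4m},
\end{equation}
and assume that all labels in the adder have norm at most $|v|^{1/3}$. Then finitely many twists in the adder add exactly $v$ to the label of $x$. The labels of the twisted vertices, summed over all these twists, add up to at most $2v$.
\end{lemma}

\begin{proof}
Let $Y_i$ and $G_i$ be the labels of $y_i$ and $y_i'$. The label of $y_i''$ is always $G_i+e_i$. We show by induction that $G_i/|G_i|$ stays within $1/(20m)$ of $e_i$.

Under this assumption we can write $v-\sum Y_i=\sum t_iG_i$ with real $t_i$. By \eqref{eq:adder}, $t_i|G_i|\geq|v|/(10m)$ if $\Theta$ is large. In particular $t_i\geq|v|^{2/3}/(10m)$. The remainder
\[
\rho=v-\sum Y_i-\sum\lfloor t_i\rfloor G_i
\]
belongs to $\N^m$, and $\rho_i\leq m|v|^{1/3}\leq\lfloor t_i\rfloor$. Perform $\lfloor t_i\rfloor-\rho_i$ twists at $y_i'$, then $\rho_i$ twists at $y_i''$, and then one twist at $y_i$. This adds $v$ to the label of $x$, and the twisted labels add up to at most $2v$.

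The new value of $G_i$ is $(\lfloor t_i\rfloor+1)G_i+Y_i+\rho_ie_i$, so its direction has moved by $O(|v|^{-2/3})$. Some label in the adder now has norm at least $|v|/m$. Hence the next vector to be added has norm at least $(|v|/m)^3\geq2|v|$. The total change of direction is therefore $O(\Theta^{-2/3})$, which closes the induction.
\end{proof}

A non-zero vector $z\in\N^m$ is \emph{central} if $\min_iz_i\geq|z|/(3m)$. Sums of central vectors are central. We take $\Theta$ so large that the following holds as well. If $z$ is central, $|z|\geq\Theta$ and $|z'|\leq2+4|z|^{1/4}$, then $v=z-z'$ satisfies \eqref{eq:adder} and $2+4|z|^{1/4}\leq(|z|/2)^{1/3}\leq|v|^{1/3}$.

\subsection{Hierarchies}
A \emph{hierarchy} is a rooted tree of finite depth in which the children of each node form a finite or infinite sequence, with the following data. Each node $W$ has a \emph{rank} $m_W\in\{1,\dots,n\}$, and the leaves have rank $1$. Each node $W$ with parent $W'$ comes with a linear map $\Z^{m_W}\to\Z^{m_{W'}}$.

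By composing these maps, a vector of $W$ can be \emph{read} in any ancestor of $W$. The standard basis vectors of $\Z^{m_W}$ are the \emph{generators} of $W$. We identify a leaf with its generator. The leaves are ordered lexicographically.

\begin{definition}
A hierarchy is \emph{$(r,C)$-regular} if every node $W$ that is not a leaf satisfies the following conditions, all vectors being read in $W$.
\begin{enumerate}
\item[(H1)] The generators of the children of $W$ are central and have norm at least $\Theta$.
\item[(H2)] There is $\zeta\in[1,2]^{m_W}$ such that every leaf below $W$ is within distance $C$ of $\R\zeta$.
\item[(H3)] Let $B_j$ be the sum of the norms of all generators of the first $j$ children of $W$ and of their descendants. Then the generators of every child of index at least $j+r$ have norm at least $B_j^4$.
\end{enumerate}
\end{definition}

By (H1) all the maps have positive entries. So centrality and the lower bounds in (H1) and (H3) pass from a child to its descendants.

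\begin{theorem}\label{thm:heights}
Consider an $(r,C)$-regular hierarchy of depth at most $D$ whose root has rank $1$. Let $(P_k)$ be an increasing sequence of leaves, and let $h_k$ be the integer obtained by reading $P_k$ in the root. If $\sum(h_k/h_{k+1})^{1/2}<\infty$, then there is an interval exchange with towers of heights $(h_k)$ whose number of intervals is bounded in terms of $n$, $r$ and $D$.
\end{theorem}

\begin{proof}
We construct rounds as in Proposition~\ref{prop:tree}, starting from a large value of $k$, with
\[
K_k=\Bigl\lfloor(1-\eta_k)\frac{h_{k+1}}{h_k}\Bigr\rfloor,\qquad
\eta_k=\Bigl(\frac{h_{k-1}}{h_k}\Bigr)^{1/2}+\Bigl(\frac{h_k}{h_{k+1}}\Bigr)^{1/2}.
\]
The summability condition of that proposition holds, since $1-K_kh_k/h_{k+1}\leq2\eta_k$.

\emph{The tree.} Let $\FF_0$ be the empty forest. To form $\FF_i$, take $2r+2$ isolated vertices, called \emph{outputs}, together with $r$ copies of $\FF_{i-1}$. Then attach an adder to every vertex of this union. These $2r+2$ outputs and the new adders are said to \emph{belong} to $\FF_i$, as opposed to those inside the copies. Each component of $\FF_D$ contains exactly one output. We obtain a tree by joining all outputs to a new vertex $a$, and $a$ to a new vertex $b$.

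To the root of the hierarchy we assign the forest $\FF_D$. If $W$ is assigned a copy of $\FF_i$, its $j$-th child is assigned the copy of $\FF_{i-1}$ numbered $j$ modulo $r$ inside it.

The \emph{reduced length} of a vertex $c$ of $\FF_D$ is $H(c)-H(b)$ if $c$ is an output, and $H(c)$ otherwise. Twists at $a$ and $b$ do not change reduced lengths.

The \emph{initial labels} of a node $W$ are vectors in $\N^{m_W}$ on the vertices of its forest. The adders belonging to the forest are in initial position, and all other labels are $e_1$. At the beginning we give $\FF_D$ the initial labels of the root as reduced lengths, and we put $H(b)=h_k$ and $H(a)=h_k-h_{k-1}$. The root is then said to be initialized.

\emph{The rounds.} At the start of round $k$ we will always have $H(b)=h_k$ and $H(a)=h_k-h_{k-1}$. Let $W$ be the deepest common ancestor of $P_{k-1}$, $P_k$ and $P_{k+1}$. We call round $k$ a \emph{round of $W$}. It has three steps.
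\begin{enumerate}
\item Going down from the root to $W$, initialize each node $W'$ that has not yet been initialized. To do so, use the adders belonging to the forest of its parent to bring every label in the forest of $W'$ to its initial value, read in the parent.
\item Take the next output $c$ belonging to the forest of $W$, in cyclic order, and let $Z$ be its label. Use the adder of $c$ that belongs to this forest to add
\begin{equation}\label{eq:v}
v=P_{k+1}-(K_k+3)P_k+P_{k-1}-Z.
\end{equation}
Then twist $c$.
\item Twist $K_k$ times at $b$ and once at $a$.
\end{enumerate}
When $c$ is twisted, its length is $h_{k+1}-(K_k+2)h_k+h_{k-1}$. So the round ends with $H(a)=h_{k+1}-h_k$ and $H(b)=h_{k+1}$, as required.

The rounds of a node $W$ and of its descendants are consecutive. Once $W$ is initialized, and as long as these rounds last, the only twists that change reduced lengths in its forest take place in that forest. So its labels can be updated by the twist rule, with a twisted output contributing its label plus $P_k$. The labels stay in $\N^{m_W}$. Read in an ancestor they give the labels for that ancestor, and read in the root they give the reduced lengths. The vertices of an adder belonging to the forest of $W$ are twisted only when this adder is used. Between two uses, only the labels of its vertices $y_i$ can change.

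It remains to check, by induction on time, that each use of an adder satisfies the hypotheses of Lemma~\ref{lem:adder}.

\emph{Growth of the labels.} Fix a node $W$ and read all vectors in $W$. In the initialization of a descendant $W'$, each vertex is adjacent to at most one of the adders in use. By Lemma~\ref{lem:adder}, the norm of its label grows by at most four times the largest norm of a generator of $W'$. In step (2) of a round $k$ of $W$ or of a descendant, both $v$ and the contribution of $c$ are at most $P_{k+1}$. So the norm of each label grows by at most $3|P_{k+1}|$. In both cases the only labels that change lie in components of $\FF_D$ in which twists take place.

\emph{Step (1).} Suppose that the $j$-th child of $W$ is being initialized. Since the initialization of $W$, the forest of this child has been used only by children of index at most $j-r$. So the labels in that forest, and in the adders that $W$ attaches to it, have norm at most $2+4B_{j-r}$. Here $B_i=0$ for $i\leq0$. Each target label $z$ is central, with $|z|\geq\max(\Theta,B_{j-r}^4)$. By the choice of $\Theta$, Lemma~\ref{lem:adder} applies.

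\emph{Step (2).} In a round $k$ of $W$, the leaves $P_{k-1}$ and $P_{k+1}$ lie under different children of $W$. Each change of child accounts for at most two rounds of $W$. Suppose that $c$ was last used for $W$ in round $k'$. As there are $2r+2$ outputs, at least $r$ changes of child occur between $P_{k'+1}$ and $P_k$. By (H3), the label $Z$ and the labels in the adder of $c$ have norm at most $2+4|P_k|^{1/4}$. The same bound holds if $c$ has not yet been used.

Let $\zeta$ be given by (H2), let $h(\zeta)$ be its value in the root, and put $t=h_k/h(\zeta)$. By centrality, $|P_k|\asymp t$ and $h_{k-1}\geq h(\zeta)/2$. Hence $t\geq1/(2\eta_k^2)$. By (H2), the leaves $P_k$ and $P_{k+1}$ are within $O(C)$ of $t\zeta$ and $t(h_{k+1}/h_k)\zeta$ respectively. Therefore
\[
P_{k+1}-K_kP_k=s\zeta+O\Bigl(C\frac{h_{k+1}}{h_k}\Bigr),\qquad s\geq\eta_kt\,\frac{h_{k+1}}{h_k}.
\]
The error term is $O(C\eta_ks)$. The remaining terms of \eqref{eq:v} are $O(t)$, and $t\leq\eta_ks$. Thus $v=s(\zeta+o(1))$, uniformly as $k\to\infty$. If the first round is taken late enough, $v$ satisfies \eqref{eq:adder} and $|v|\geq|P_k|$. So Lemma~\ref{lem:adder} applies again.
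\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odometer}]
The odometer is the translation by $1$ on $\varprojlim\Z/h_k\Z$, where $h_k$ divides $h_{k+1}$ and $h_k\to\infty$. Passing to a subsequence, we may assume that $h_1\geq\Theta$ and $h_{k+1}\geq(h_1+\dots+h_k)^4$. Apply Theorem~\ref{thm:heights} with $n=r=D=1$. The tree has $17$ edges, so there are at most $102$ intervals. By \eqref{eq:levels}, $\ell_k(x)$ converges in the odometer to some $\pi(x)$, and $\ell_k(x)$ is the residue of $\pi(x)$ modulo $h_k$ for large $k$. Lemma~\ref{lem:iso} applies.
\end{proof}

\section{Following a line with lattice points}

We now approximate an arbitrary line by the leaves of a regular hierarchy, with bounds that do not depend on its Diophantine properties.

\begin{lemma}\label{lem:center}
There is $C_1=C_1(n)$ with the following property. Let $g_1,\dots,g_l$ be linearly independent, with $l\leq n$, and let $y=\sum y_ig_i$ with $\max|y_i|\geq C_1$. Then there are linearly independent $z_1,\dots,z_l\in\sum\Z g_i$ such that $z_j-y\in\sum[-C_1,C_1]g_i$ for all $j$, and a positive multiple of $y$ belongs to $\sum[1,2]z_j$.
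\end{lemma}

\begin{proof}
Assume that $|y_1|$ is maximal, and let $y^*$ be obtained by rounding the coordinates of $y$. For a large integer $A=A(n)$, put $z_1=y^*-A(g_2+\dots+g_l)$ and $z_i=y^*+Ag_i$ for $i\geq2$. Then $y^*$ is the average of the $z_j$. Moreover $y=(y_1/y_1^*)y^*+\sum_{i\geq2}O(1)g_i$. So the coordinates of $y$ in the basis $(z_j)$ are $1/l+O(1/A+1/|y_1|)$, and the multiple $3ly/2$ works.
\end{proof}

\begin{proposition}\label{prop:follow}
There are $r$ and $C$, depending only on $n$, with the following property. Let $m\leq n$, $\zeta\in[1,2]^m$ and $S\geq1$. Then there is a finite $(r,C)$-regular hierarchy of depth at most $m$ whose root has rank $m$, and whose generators, read in the root, have total norm $O(S)$. Moreover, if $P_1,\dots,P_L$ are its leaves, there are numbers $1=S_0\leq S_1\leq\dots\leq S_L=S$ and $\delta_k\geq S_k/S$ such that
\begin{equation}\label{eq:follow}
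|P_k|\asymp S_{k-1},\qquad \frac{\dist(P_k,\R\zeta)}{|P_k|}\ll\frac{\delta_k}{S_k},\qquad \sum_k\delta_k^{1/4}\ll1.
\end{equation}
\end{proposition}

\begin{proof}
We use induction on $m$. Note that \eqref{eq:follow} implies (H2) at the root. Let $R=R(n)$ be a large integer, and put $R_j=R^{2^j}$. If $m=1$, we take a single leaf $P_1=R$ with $\delta_1=1$.

Let $m\geq2$. The first child of the root is the leaf $P_1$ obtained by rounding $R\zeta$, with $S_1=\min(R_1,S)$ and $\delta_1=1$. The other children will cover the ranges $[R_j,R_{j+1}]$ for $j\geq1$.

\emph{Choice of a precision.} Let $E(t,\delta)$ be the real span of the vectors $z\in\Z^m$ with $|z|\leq t$ and $\dist(z,\R\zeta)\leq\delta$. Let $\delta(j)$ be the smallest $\delta\in\{1,2^{-1},\dots,2^{-j}\}$ such that
\[
E(R_{j-1},\delta)=E(R_{j+2},\delta).
\]
This equality always holds for $\delta=1$, when both sides are $\R^m$. For fixed $\delta$ the spaces increase with $t$, so it fails for at most $3m$ values of $j$. Hence $\delta(j)>2^{-i}$ for at most $i+3m$ values of $j$, and
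\begin{equation}\label{eq:sumdelta}
\sum_j\delta(j)^{1/4}\ll1.
\end{equation}

\emph{Lowering the rank.} Fix $j$, and write $\delta=\delta(j)$. We claim that $[R_j,R_{j+1}]$ can be cut into at most four intervals $[T,T']$, each with the following property. There are linearly independent $g_1,\dots,g_l\in\Z^m$, with $l<m$, and a positive unit vector $\zeta'$ in their span, such that
\begin{equation}\label{eq:sub}
|g_i|\ll T,\qquad \dist(g_i,\R\zeta)\ll\delta,\qquad \dist(\zeta',\R\zeta)\ll\delta/T'.
\end{equation}
Choose a basis $(f_i)$ of $E=E(R_{j-1},\delta)$ among the integer vectors that define it.

Suppose first that $E\neq\R^m$. By Dirichlet's theorem there is a positive integer $t\ll\delta^{-m}$ such that $tR_{j+1}\zeta$ is within $\delta$ of some $z\in\Z^m$. Since $\delta\geq2^{-j}$ and $R$ is large, $|z|\leq R_{j+2}$. So $z\in E$. We take a single interval, with $g_i=f_i$ and $\zeta'=z/|z|$.

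Suppose now that $E=\R^m$. Write $\zeta=\sum x_if_i$ with $|x_1|$ maximal, and put $\theta=x_2/x_1$. We have $|x_1|\geq1/R_{j-1}$. So as $T$ runs over $[R_j,R_{j+1}]$, the number $|x_1|T$ stays in $[X_0,X_0^4]$, where $X_0=|x_1|R_j$.

Given $X\geq1$, let $q\leq X<q'$ be consecutive denominators of convergents of $\theta$. The first of these convergents is within $1/q'$ of $\theta$, and we use it on $[X,q']$. The second is within $1/q'^2$, and we use it on $[q',q'^2]$. If there is no $q'$, we use $\theta$ itself from $X$ on. Doing this twice, we cut $[R_j,R_{j+1}]$ into at most four intervals $[T,T']$, each with a fraction $p/q$ such that
\[
q\leq|x_1|T,\qquad |\theta-p/q|\leq\frac1{|x_1|T'}.
\]
The vector $\zeta''=\zeta+(x_1p/q-x_2)f_2$ is within $\delta/T'$ of $\R\zeta$, and within $1/R$ of $\zeta$. Let $g_1$ be obtained by rounding the coordinates of $(q/x_1)\zeta''$ in the basis $(f_i)$. The first two of these coordinates are already the integers $q$ and $p$. So $g_1,f_3,\dots,f_m$ span a hyperplane containing $\zeta''$, and \eqref{eq:sub} holds with $\zeta'=\zeta''/|\zeta''|$. This proves the claim.

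\emph{The children.} Discard the intervals with $T\geq S$, and cut the last remaining one at $S$. For each interval $[T,T']$, apply Lemma~\ref{lem:center} to $y=C_2T\zeta'$, where $C_2=C_2(n)$ is large. The resulting vectors $z_i$ are central, and
\[
T\leq|z_i|\ll T,\qquad \dist(z_i,\R\zeta)\ll\delta.
\]
Attach to the root a child of rank $l$, with the map $e_i\mapsto z_i$. Some vector of $[1,2]^l$ is sent to a multiple of $\zeta'$. Apply the induction hypothesis to this vector, with $S'=T'/T$, and hang the resulting hierarchy from the child.

Let $P'_k$, $S'_k$ and $\delta'_k$ be its data. Read in the root, $P'_k$ has norm $\asymp T|P'_k|$, and its distance to $\R\zeta$ is
\[
\ll\delta\,\frac{\delta'_k|P'_k|}{S'_k}+\frac{\delta}{T'}\,T|P'_k|
\ll\delta\,\frac{\delta'_k|P'_k|}{S'_k},
\]
because $\delta'_k\geq S'_k/S'$. To this leaf we assign the numbers $TS'_k$ and $(\delta+T'/S)\delta'_k$ in the roles of $S_k$ and $\delta_k$. The second is at least $TS'_k/S$. The first two estimates of \eqref{eq:follow} hold. The third follows from \eqref{eq:sumdelta} and from the bound $\sum(T'/S)^{1/4}\ll1$, where the sum is over the intervals.

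Finally, the generators of this child and of its descendants have total norm $O(T')$. This gives the bound $O(S)$. It also gives (H3) at the root, since there are at most four children for each $j$ and $R_{j+1}=R_j^2$.
\end{proof}

\section{Tilings of the torus}

From now on $d\geq2$, and $\alpha\in\R^d$ is such that $1,\alpha_1,\dots,\alpha_d$ are rationally independent. For $z=(h(z),p(z))\in\R\times\R^d$, put
\[
w(z)=h(z)\alpha-p(z).
\]
The kernel of $w$ is spanned by $\xi=(1,\alpha)$. If $z\in\Z^n$, then $w(z)$ is a lift of $h(z)\alpha\in\T^d$.

Let $z_0,\dots,z_d$ be a basis of $\Z^n$ with $q=h(z_0)>0$. Write $\xi=\sum\epsilon_iz_i$, and put $\epsilon=(\epsilon_1,\dots,\epsilon_d)$ and $\beta=p(z_0)/q$. Let $U$ be the matrix with columns $p(z_i)-h(z_i)\beta$, $1\leq i\leq d$. These columns form a basis of $\Z^d+\Z\beta$. Hence $|\det U|=1/q$, and the sets
\begin{equation}\label{eq:tiles}
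\ell\beta+U(0,1)^d,\qquad 0\leq\ell<q,
\end{equation}
are pairwise disjoint in $\T^d$. Moreover
\begin{equation}\label{eq:coordinates}
\alpha=\beta+U\epsilon,\qquad
U^{-1}w(z)=h(z)\epsilon-(\nu_1,\dots,\nu_d)\quad\text{for } z=\sum\nu_iz_i.
\end{equation}

\begin{proposition}\label{prop:basis}
For every large integer $M$ and every $\rho>0$, there is such a basis with $\|U\|\leq\rho$, for which $T_0=q$ and $T_i=1/\epsilon_i$, $1\leq i\leq d$, satisfy
\begin{equation}\label{eq:scales}
T_1\geq M^dT_0,\qquad \tfrac12M^{d-i}\leq\frac{T_{i+1}}{T_i}\leq2M^{d-i}\quad(1\leq i<d).
\end{equation}
\end{proposition}

\begin{proof}
\emph{A first basis.} Let $z_0=(q_0,p_0)$ be a best approximation of $\alpha$. This means that it minimizes $|w|$ among the integer vectors with $0<h\leq q_0$. It is primitive. We let $q_0\to\infty$, and we write $w_0=w(z_0)$.

The map $u(z)=h(z)p_0/q_0-p(z)$ sends $\Z^n$ onto $\Lambda=\Z^d+\Z p_0/q_0$, with kernel $\Z z_0$. We have $w(z)=u(z)+h(z)w_0/q_0$. Every non-zero $u\in\Lambda$ has a preimage with $|h|\leq q_0/2$, so $|u|\geq|w_0|/2$. If $v$ is in the dual lattice $\Lambda^*\subset\Z^d$, then $v\cdot\alpha$ is within $O(|v|/q_0)$ of an integer. So the norm of the shortest non-zero vector of $\Lambda^*$ tends to infinity.

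Take a reduced basis $(u_i)$ of $\Lambda$, so that the dual basis $(v_i)$ satisfies $|u_i||v_i|\ll1$. Then $u_i\to0$ and $|v_i\cdot w_0|\ll1$. Lift $u_i$ to $z_i\in\Z^n$ with $q_0\leq h(z_i)<2q_0$, and write $q_0\xi=\sum\mu_iz_i$. Applying $u$ gives $\mu_i=-v_i\cdot w_0$ for $i\geq1$. Applying $h$ gives $q_0=\sum\mu_ih(z_i)$. Hence
\[
q_0\leq h(z_i)<2q_0,\qquad w(z_i)\to0\qquad(0\leq i\leq d),\qquad |\mu|\asymp1.
\]
Only these properties will be used, so we may reorder the basis to make $|\mu_0|$ maximal.

\emph{Making $d$ coordinates small.} Let $R$ be a large integer, depending only on $d$ and $M$. We look for a new basis $(z_i')$, with transition matrix bounded in terms of $R$, such that the new coordinates $\mu_i'$ satisfy
\begin{equation}\label{eq:small}
h(z_0')\gg q_0,\qquad |\mu_i'|\,h(z_0')\ll q_0/R\quad(1\leq i\leq d).
\end{equation}
For $i\geq1$ choose coprime integers $a_i$ and $b_i$, with $1\leq b_i\leq R$, such that $\gamma_i=b_i\mu_i-a_i\mu_0$ satisfies $|\gamma_i|\leq|\mu_0|/R$. Put $B=d^2+d+1$.

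Suppose that $|\gamma_i|\geq R^{-B}$ for some $i$. Since $d\geq2$, there is an index $j\notin\{0,i\}$. Apply a unimodular change to the $d$ coordinates other than $\mu_j$, so that one of them becomes $\gamma_i$. Then subtract multiples of $\gamma_i$ from the other $d-1$, so that they are at most $|\gamma_i|$ in absolute value. The vector $z_j$ is unchanged, and \eqref{eq:small} holds with $z_0'=z_j$.

Otherwise, let $y$ be the primitive integer vector proportional to $(1,a_1/b_1,\dots,a_d/b_d)$, with $1\leq y_0\leq R^d$. Then $\mu=(\mu_0/y_0)y+O(R^{-B})$. So for a suitable sign, $z_0'=\pm\sum y_iz_i$ has $h(z_0')\asymp y_0q_0$. Complete $y$ to a unimodular matrix with entries $O(R^d)$. Its inverse has entries $O(R^{d^2})$, so $\mu_i'=O(R^{d^2-B})$ for $i\geq1$. Again \eqref{eq:small} holds.

\emph{Spacing the coordinates.} After reordering $z_1',\dots,z_d'$ and changing a sign, we have $\mu_d'\geq|\mu_i'|$ for all $i\geq1$. Then $\mu_d'>0$, because $\xi$ is irrational. For $1\leq i<d$, replace $\mu_i'$ by
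\[
\mu_i'+M^{1+2+\dots+(d-i)}\mu_d'.
\]
This change of basis fixes $z_0'$. As $\epsilon_i=\mu_i'/q_0$, it gives \eqref{eq:scales} if $R$ is large enough.

The columns of $U$ are $h(z_i')w(z_0')/h(z_0')-w(z_i')$. All transition matrices are bounded independently of $q_0$, so these columns tend to $0$.
\end{proof}

\begin{lemma}\label{lem:points}
For a basis satisfying \eqref{eq:scales}, there are linearly independent vectors $F_0=z_0,F_1,\dots,F_d$ in $\Z^n$ such that $h(F_l)=T_l(1+O(1/M))$ and the $i$-th coordinate of $U^{-1}w(F_l)$ is
\[
O(M^{-(d-i+1)})\quad\text{if } i\leq l,\qquad h(F_l)/T_i\quad\text{if } i>l.
\]
In particular $U^{-1}w(F_l)=O(1/M)$.
\end{lemma}

\begin{proof}
Let $l\geq1$ and $t_l=T_l$. For $i=l-1,\dots,1$, let $t_i$ be a multiple of $T_i$ nearest to $t_{i+1}$. Put $\nu_i=t_i/T_i$ for $1\leq i\leq l$, and $\nu_i=0$ for $i>l$. Choose $\nu_0$ so that $F_l=\sum\nu_iz_i$ satisfies $|h(F_l)-t_1|\leq T_0/2$. Then
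\[
|h(F_l)-t_i|\leq\tfrac12(T_0+\dots+T_{i-1})\leq T_{i-1}\qquad(1\leq i\leq l).
\]
The estimates follow from \eqref{eq:coordinates} and \eqref{eq:scales}. Since $\nu_l=1$, the $F_l$ are independent.
\end{proof}

\section{Construction of the isomorphism}

We now prove Theorem~\ref{thm:main}. A rotation of the circle is an exchange of two intervals, so we keep the assumption $d\geq2$.

\subsection{The heights}
Let $M_s=2^sM_0$, where $M_0$ is a large integer. For each $s\geq1$ choose a basis by Proposition~\ref{prop:basis} with $M=M_s$, and denote its data by $U_s$, $q_s$ and $T_{i,s}$. Since $\rho$ is arbitrary and $q=1/|\det U|$, we can arrange that
\begin{equation}\label{eq:sparse}
q_1\geq\Theta,\qquad \|U_s^{-1}\|\,\|U_{s+1}\|\leq1/M_s,\qquad q_{s+1}\geq(M_sT_{d,s})^5.
\end{equation}
Fix $s$ and drop it from the notation. We define the \emph{$s$-th block}, a finite list of integer vectors whose heights increase from $q_s$ and stay below $q_{s+1}$. It begins with the vectors $F_0,\dots,F_d$ of Lemma~\ref{lem:points}.

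Put $T_*=M^{1/4}T_d$. Apply Lemma~\ref{lem:center} to $F_0,\dots,F_d$ and $y=T_*\xi$. We obtain $n$ integer vectors $z_i^*$ with
\[
h(z_i^*)\asymp T_*,\qquad U^{-1}w(z_i^*)=O(1/M),
\]
and $\zeta\in[1,2]^n$ such that $\sum\zeta_iz_i^*$ is proportional to $\xi$. Apply Proposition~\ref{prop:follow} to $\zeta$ and $S=q_{s+1}/T_*$. We regard its leaves $P_k$ as vectors of $\Z\times\Z^d$ through $e_i\mapsto z_i^*$. Then
\begin{equation}\label{eq:slope}
h(P_k)\asymp T_*S_{k-1},\qquad \frac{|U^{-1}w(P_k)|}{h(P_k)}\ll\frac{\delta_k}{MT_*S_k}.
\end{equation}
Replace $\delta_k$ by $\max(2^{-k},\max_l2^{-|k-l|}\delta_l)$. The estimates \eqref{eq:follow} and \eqref{eq:slope} remain true, and now $\delta_1\geq1/2$ and $\delta_{k+1}\geq\delta_k/2$.

We select some of the leaves, working downwards. Start with $h'=q_{s+1}$. Select $P_k$, where $k$ is the largest index with
\[
(M/\delta_k)^{1/2}h(P_k)\leq h'.
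\]
Replace $h'$ by $h(P_k)$, and repeat as long as possible. Since $M$ is large, the selected indices decrease. The selected leaves, in increasing order, complete the block.

For a selected $P_k$, the corresponding $h'$ is the height that follows it. We have $h'\ll(M/\delta_k)^{1/2}T_*S_k$. Indeed, either $P_k$ is the last leaf and $h'\leq T_*S_k$, or $k+1$ fails the test. By \eqref{eq:slope},
\begin{equation}\label{eq:selected}
\frac{h(P_k)}{h'}\leq\Bigl(\frac{\delta_k}M\Bigr)^{1/2},\qquad
\frac{h'}{h(P_k)}\,|U^{-1}w(P_k)|\ll\Bigl(\frac{\delta_k}M\Bigr)^{1/2}.
\end{equation}
When the selection stops, $k=1$ fails the test. So the height $h'$ that follows $F_d$ satisfies $T_*\ll h'\ll M^{1/2}T_*$, and
\begin{equation}\label{eq:junction}
\frac{h(F_d)}{h'}\ll M^{-1/4},\qquad \frac{h'}{h(F_d)}\,|U^{-1}w(F_d)|\ll M^{-1/4}.
\end{equation}

Let $(Q_k)$ be the concatenation of all the blocks, and put $h_k=h(Q_k)$. By \eqref{eq:scales}, \eqref{eq:selected} and \eqref{eq:junction}, the $s$-th block contributes $O(M_s^{-1/8})$ to $\sum(h_k/h_{k+1})^{1/2}$. So this series converges.

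The $h_k$ are the values of an increasing sequence of leaves in the following hierarchy. The root has rank $1$. For each $s$ in turn, it has $d+1$ leaves with values $h(F_0),\dots,h(F_d)$, followed by a child of rank $n$ with the map $e_i\mapsto h(z_i^*)$. From this child hangs the hierarchy given by Proposition~\ref{prop:follow}.

At the root, (H1) and (H2) are clear. The generators with block index at most $s$ have total norm $O(q_{s+1})$. Those with block index at least $s+2$ have norm at least $q_{s+2}\geq q_{s+1}^5$. This gives (H3) with $r=2(d+2)$. So the hierarchy is regular with constants depending only on $d$, and its depth is at most $n+1$.

By Theorem~\ref{thm:heights}, there is an exchange $T$ of at most $N(d)$ intervals with towers of heights $(h_k)$.

\subsection{The isomorphism}
Let $x$ satisfy \eqref{eq:levels} from the beginning of the $s$-th block on. The measure of the set of such $x$ tends to $1$ as $s\to\infty$. Let $k$ be the first index of the block, so that $h_k=q_s$ and $Q_{k+l}=F_l$ for $0\leq l\leq d$. Put
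\[
\Delta_s(x)=\sum_{k'\text{ in block }s}j_{k'}(x)\,w(Q_{k'})\in\R^d.
\]
We claim that the $i$-th coordinate of $U_s^{-1}\Delta_s(x)$ is
\begin{equation}\label{eq:position}
\frac{\ell_{k+i}(x)}{h_{k+i}}+O(M_s^{-1/4}).
\end{equation}

Recall that $0\leq j_{k'}<h_{k'+1}/h_{k'}$. By \eqref{eq:selected} and \eqref{eq:junction}, the vector $F_d$ and the selected leaves contribute $O(M^{-1/4})$ in total. For $F_l$ with $l<d$ we use Lemma~\ref{lem:points}.
\begin{itemize}
\item If $l\geq i$, the contribution is $O(M^{d-l}M^{-(d-i+1)})=O(1/M)$.
\item If $l<i-1$, it is at most $h_{k+l+1}/T_i=O(1/M)$.
\item If $l=i-1$, it equals $(\ell_{k+i}-\ell_{k+i-1})/T_i=\ell_{k+i}/h_{k+i}+O(1/M)$.
\end{itemize}
This proves the claim.

In particular $|\Delta_s(x)|\ll\|U_s\|$, and the same bound holds for the partial sums of $\Delta_s(x)$. By \eqref{eq:sparse} these norms decrease geometrically. Hence $\ell_{k'}(x)\alpha$ converges in $\T^d$ as $k'\to\infty$, and its limit is
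\[
\pi(x)=\ell_k(x)\alpha+\sum_{s'\geq s}\Delta_{s'}(x).
\]
By \eqref{eq:sparse}, the terms with $s'>s$ add up to $O(1/M_s)$ after multiplication by $U_s^{-1}$. By \eqref{eq:coordinates} and \eqref{eq:scales}, $\ell_k\alpha=\ell_k\beta+U_s(\ell_k\epsilon)$ with $\ell_k\epsilon=O(1/M_s)$. Therefore
\[
\pi(x)=\ell_k(x)\beta+U_sY(x),
\]
where the coordinates of $Y(x)$ are again given by \eqref{eq:position}.

The function $\ell_{k+i}$ is uniformly distributed on $X_{k+i}$. So $Y(x)\in(0,1)^d$ outside a set of measure $O(M_s^{-1/4})$. For the remaining $x$, the point $\pi(x)$ lies in the set \eqref{eq:tiles} of index $\ell=\ell_k(x)$. These sets are disjoint, so $\pi(x)$ determines $\ell_k(x)$. By Lemma~\ref{lem:iso}, $\pi$ is an isomorphism. This proves Theorem~\ref{thm:main}. \qed

\section{Bound on Hausdorff dimension}

\begin{proof}[Proof of Theorem~\ref{thm:dimension}]
Let $\phi:[0,1)\to\T^d$ be a step function with rational values and rational discontinuities. Let $A_\phi$ be the set of $\alpha$ with the following property. There are an exchange $T$ of $N$ intervals and a measurable map $\pi$ with $\pi\circ T=\pi+\alpha$, such that $\pi$ is within $1/100$ of $\phi$ outside a set of measure $1/100$. The countably many sets $A_\phi$ cover the set in the statement. So it suffices to bound the dimension of one of them. Constants may now depend on $\phi$ and $N$.

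Fix an integer $t\geq1$. For $j<t$, the point $T^jx$ is $x$ plus an integer combination of the lengths of the intervals, with coefficients at most $t$ in absolute value. So the sequence $(\phi(T^jx))_{j<t}$ is determined by the permutation of $T$ and by the signs of $O(t^N)$ fixed affine functions of $N$ parameters, namely $x$ and $N-1$ of the lengths. An arrangement of $K$ hyperplanes in $\R^N$ has $O(K^N)$ faces. Hence there are $O(t^{N^2})$ such sequences.

If $\alpha\in A_\phi$, then by averaging there is $x$ such that $\phi(T^jx)$ is within $1/100$ of $\pi(x)+j\alpha$ for at least $99\%$ of the $j<t$. Suppose that $\alpha$ and $\alpha'$ give rise in this way to the same sequence. Then $j(\alpha-\alpha')$ is within $1/50$ of a fixed point for at least $98\%$ of the $j<t$. So for each $i$,
\[
\Bigl|\sum_{j<t}e^{2\pi\sqrt{-1}\,j(\alpha_i-\alpha_i')}\Bigr|\geq t/2,
\]
which forces $\dist(\alpha_i-\alpha_i',\Z)\leq1/t$. Thus $A_\phi$ is covered by $O(t^{N^2})$ cubes of side $2/t$, and its dimension is at most $N^2$.

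For the assertion about $\T^\N$, apply this bound, for each $N$, to the first $N^2+1$ coordinates.
\end{proof}

\end{document}
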